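# A Kronecker–Weber theorem for mixed Tate motives

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every period of a mixed Tate motive over $\mathbb Q$ is a $\mathbb Q[(2\pi i)^{\pm1}]$-linear combination of cyclotomic multiple zeta values. More generally, a mixed Tate motive over an abelian number field comes from the fundamental groupoid of $\mathbb G_m\setminus\mu_N$, for some $N$, if and only if its Kummer classes are generated by units and rational numbers. The result controls depth and ramification, and it shows that the depth-graded cyclotomic Lie coalgebra is cofree in the limit over $N$. The proof rests on a vanishing theorem for the homology of $GL_d(\mathbb Q)$.

## 1. Introduction

Eskandari [Es] classifies graded-independent mixed motives with maximal unipotent radicals. His paper ends with a family of mixed Tate motives over $\mathbb Q$ whose period matrices involve $\zeta(a)$, $\log r$, $\zeta(c)$ and three further numbers. He notes that, except for a few values of $r$, the nature of these three numbers is unknown. This is a case of a basic question going back to Deligne and Goncharov: which mixed Tate periods are cyclotomic multiple zeta values?

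Up to sign, these values are the iterated integrals

$$I(0;\eta_1,0^{l_1},\dots,\eta_d,0^{l_d};1)=(-1)^d\sum_{0<m_1<\dots<m_d}\ \prod_{i=1}^d\frac{(\eta_{i+1}/\eta_i)^{m_i}}{m_i^{\,l_i+1}},\tag{1}$$

where the $\eta_i$ are roots of unity and $\eta_{d+1}=1$. The integer $d$ is the *depth*. The integral has *level* $N$ if all $\eta_i$ lie in $\mu_N$.

Let $F\subset\mathbb C$ be a number field and $MT(F)$ its category of mixed Tate motives. The *Kummer classes* of a motive are the classes in $F^\times\otimes\mathbb Q$ of its subquotients that are extensions of some $\mathbb Q(n)$ by $\mathbb Q(n+1)$. For a subspace $\Gamma\subset F^\times\otimes\mathbb Q$, let $MT(F,\Gamma)$ be the category of motives with Kummer classes in $\Gamma$ [DG]. Let $\mathcal H(F,\Gamma)$ be its ring of effective motivic periods, and let $\mathbb L$ be the motivic version of $2\pi i$.

### Known results

Let $\Gamma(N)$ be the span of the classes $1-\eta$ with $\eta\in\mu_N\setminus\{1\}$. Following Hirose, let $P(N)$ be the assertion that motivic iterated integrals of level $N$ span $\mathcal H(\mathbb Q(\mu_N),\Gamma(N))$ over $\mathbb Q[\mathbb L]$.

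- Deligne [De] proved $P(N)$ for $N=2,3,4,8$, and a variant for $N=6$.
- Brown [Br] proved $P(1)$.
- Hirose [Hi] proved $P(N)$ when $N$ is a power of $2$ or of $3$.
- Goncharov [Go1] showed that $P(N)$ is false for every prime $N\ge5$.

The positive results do not cover $MT(\mathbb Z[1/p])$ for any prime $p\ge5$.

In another direction, Kupers, Rudenko and Sierra [KRS] recently proved Goncharov's universality conjecture: the periods of $MT(F)$ are expressible by multiple polylogarithms at points of $F$. That statement allows arbitrary points of $F$, and it does not control depth or ramification.

### New results

Fix a nonempty set $S$ of primes, possibly the set of all primes. Call a root of unity *$S$-regular* if its order is divisible by a prime in $S$. Call the integral (1) *$S$-regular* if $\eta_i/\eta_j$ is $S$-regular for all $1\le i<j\le d+1$. Such an integral converges, and the points $0,\infty,\eta_1,\dots,\eta_d,1$ remain distinct modulo every prime not above $S$.

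Let $\Gamma_S$ be the span of the classes $1-\eta$ with $\eta$ $S$-regular, and put

$$\mathcal H_S=\varinjlim_N\ \mathcal H\bigl(\mathbb Q(\mu_N),\ \Gamma_S\cap(\mathbb Q(\mu_N)^\times\otimes\mathbb Q)\bigr).$$

Let $C_\bullet$ be the coradical filtration, recalled in §2. It is exhaustive.

**Theorem A.** *For every $d\ge0$, the $\mathbb Q[\mathbb L]$-module $C_d\mathcal H_S$ is spanned by the $S$-regular motivic iterated integrals of depth at most $d$.*

If $S$ contains the primes dividing $N$, then $\Gamma(N)\subset\Gamma_S$. So for every $N$, all periods that are missing at level $N$ appear at higher levels, as integrals with good reduction outside $S$.

**Corollary B.**

1. *Let $M$ be a mixed Tate motive over $\mathbb Q$, unramified outside $S$, with $k$ distinct weights. Every period of $M$ is a $\mathbb Q[(2\pi i)^{\pm1}]$-linear combination of $S$-regular cyclotomic multiple zeta values of depth at most $k-1$.*
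2. *Let $F/\mathbb Q$ be abelian and $M\in MT(F)$. The Kummer classes of $M$ lie in $(\mathcal O_F^\times\,\mathbb Q^\times)\otimes\mathbb Q$ if and only if, over some $\mathbb Q(\mu_N)\supset F$, the motive $M$ belongs to the Tannakian category generated by the motivic fundamental groupoid of $\mathbb G_m\setminus\mu_N$, with its standard tangential base points.*

Part 2 applies to every mixed Tate motive over $\mathbb Q$ or over $\mathcal O_F$. Part 1 answers Eskandari's question for every $r$: his three unknown periods are combinations of cyclotomic multiple zeta values, of depths at most $2$, $2$ and $3$.

**Corollary C.** *In the Hopf algebra of motivic cyclotomic multiple zeta values of all levels, modulo $\mathbb L$, the depth filtration equals the coradical filtration. The associated graded Hopf algebra is the shuffle algebra on its depth-one part.*

Thus the modular relations in the depth-graded motivic Lie algebra at finite level disappear in the limit. Our proof gives no bound on the level needed for a given motive.

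### Method and credits

We reduce Theorem A to the surjectivity of an iterated coproduct, as in [De, Hi]. The link between this coproduct and arithmetic groups is due to Goncharov [Go1]. We express it through the bar complex of the Steinberg module, an idea used by Charlton, Radchenko and Rudenko [CRR] for polylogarithms as functions on a torus.

When all levels are taken together, the distribution relations enlarge the symmetry group from $GL_d(\mathbb Z)$ to $GL_d(\mathbb Q)$. For $d=2$ this is the mechanism that makes Sharifi's map Eisenstein [SV].

The main new ingredients are a sheaf of Orlik–Solomon algebras on adelic space and a homological vanishing theorem for its sections (Theorem 4.1). The automorphic part follows the pattern of Borel–Yang [BY] and Blasius–Franke–Grunewald [BFG]. The Borel–Yang theorem is also a key input to [KRS], whose results we do not use.

## 2. The motivic coproduct

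The facts recalled here come from [DG] and [Go2]. They are collected in [Hi, §§1–3.1].

Let $\mathcal A(F,\Gamma)=\mathcal H(F,\Gamma)/(\mathbb L)$. This is the graded Hopf algebra of the unipotent radical of the motivic Galois group, for the canonical fibre functor. It is the largest graded Hopf subalgebra of $\mathcal A(F,F^\times\otimes\mathbb Q)$ with degree-one part $\Gamma$. Its primitive elements in degree $n\ge2$ form $K_{2n-1}(F)\otimes\mathbb Q$. There is a noncanonical isomorphism of graded comodule algebras

$$\mathcal H(F,\Gamma)\cong\mathcal A(F,\Gamma)[\mathbb L],\tag{2}$$

compatible with changing $\Gamma$. Extension of the field $F$ induces injections of these rings.

Put $\mathcal A_S=\mathcal H_S/(\mathbb L)$, and let $\mathcal P$ be its space of primitive elements. On both $\mathcal H_S$ and $\mathcal A_S$, define

$$C_{-1}=0,\qquad C_d=\{\xi:\Delta\xi-1\otimes\xi\in\mathcal A_S\otimes C_{d-1}\}.$$

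The coproduct induces injections $\mathcal D:\mathrm{gr}^C_d\mathcal A_S\to\mathcal P\otimes\mathrm{gr}^C_{d-1}\mathcal A_S$. Iterating them gives the injective *symbol map*

$$\mathrm{gr}^C_d\mathcal A_S\hookrightarrow\mathcal P^{\otimes d}.$$

An integral (1) of depth $d$ lies in $C_d$ [Hi, §2]. If it is $S$-regular, it lies in $\mathcal H_S$. Indeed, by Goncharov's coproduct formula, the iterated integrals with all entries in $\{0,1,\eta_1,\dots,\eta_d\}$ generate a graded Hopf algebra through which its coaction factors. The degree-one part of this Hopf algebra is spanned by nonzero differences of these points, and so lies in $\Gamma_S$.

### Depth one

For $a\in\mathbb Q/\mathbb Z$ write $e(a)=e^{2\pi ia}$. Let $\langle a;l\rangle$ be the motivic integral $I(0;e(a),0^l;1)$ modulo $\mathbb L$. For $a\ne0$, the element $\langle a;0\rangle$ is the class of $1-e(a)$. By [DG, Théorème 6.8], for $l\ge1$ the $\langle a;l\rangle$ span the degree $l+1$ part of $\mathcal P$. Moreover, for $(a,l)\ne(0,0)$ and $m\ge1$,

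$$\langle-a;l\rangle=(-1)^l\langle a;l\rangle,\qquad\langle a;l\rangle=m^l\sum_{mb=a}\langle b;l\rangle.\tag{3}$$

**Lemma 2.1.** *The $\langle a;l\rangle$ with $e(a)$ $S$-regular span $\mathcal P$.*

*Proof.* In degree one this is the definition of $\Gamma_S$. Suppose $l\ge1$ and $e(a)$ is not $S$-regular. Choose a power $q>1$ of a prime in $S$ with $qa=a$. Then (3) gives

$$(1-q^l)\langle a;l\rangle=q^l\sum_{qb=0,\ b\ne0}\langle a+b;l\rangle,$$

and each $e(a+b)$ is $S$-regular. ∎

### Higher depth

For $a\in(\mathbb Q/\mathbb Z)^d$, define a linear map $\Phi\mapsto I(a,\Phi)$ from $\mathbb Q[u_1,\dots,u_d]$ to $\mathrm{gr}^C_d$ by

$$I\Bigl(a,\prod_{i=1}^d\frac{(u_i-u_{i+1})^{l_i}}{l_i!}\Bigr)=I(0;e(a_1),0^{l_1},\dots,e(a_d),0^{l_d};1).$$

Here $u_{d+1}=0$, and we also put $a_{d+1}=0$.

Let $\sum'$ denote summation over pairs $(i,j)$ with $1\le i\le d$, $1\le j\le d+1$ and $j=i\pm1$. For such a pair, write

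$$\Phi=\sum_r\frac{(u_i-u_j)^r}{r!}\,\Phi_{ij,r},$$

where $\Phi_{ij,r}$ does not involve $u_i$. A superscript $(i)$ will mean that the $i$th entry is deleted. Goncharov's formula, in its depth-graded form [Hi, §3.1], is

$$\mathcal D\,I(a,\Phi)={\sum}'(j-i)\sum_r\langle a_i-a_j;r\rangle\otimes I(a^{(i)},\Phi_{ij,r}).\tag{4}$$

To compare with the binomial form in [Hi], take $\Phi$ to be the basis polynomial above. For $i=1$ only $r=l_1$ occurs. For $i\ge2$, the polynomial $\Phi_{ij,r}$ is a multiple of the basis polynomial in which $l_{i-1},l_i$ are replaced by $l_{i-1}+l_i-r$. The multiple is $(-1)^{r-l_i}\binom r{l_i}$ if $j=i+1$, and $(-1)^{l_{i-1}}\binom r{l_{i-1}}$ if $j=i-1$.

Sections 3–6 prove the following statement.

**Proposition 2.2.** *For $d\ge1$, the symbols of the $S$-regular integrals of depth $d$ span $\mathcal P^{\otimes d}$.*

*Proof of Theorem A and Corollary C.* The symbol map is injective. So by Proposition 2.2 and induction on $d$, the $S$-regular integrals of depth at most $d$ span $C_d\mathcal A_S$. By (2), the kernel of $C_d\mathcal H_S\to C_d\mathcal A_S$ is $\mathbb L\,C_d\mathcal H_S$. Induction on the degree gives Theorem A.

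Now let $S$ be the set of all primes. Then $\mathcal A_S$ contains every cyclotomic integral, so it is the Hopf algebra of Corollary C, and its depth filtration is $C_\bullet$. The symbol map is bijective and takes products to shuffle products. ∎

*Proof of Corollary B.* After a Tate twist we may assume that $M$ is effective.

(1) Each $p\in S$ lies in $\Gamma_S$, because $p=\prod_{j=1}^{p-1}(1-e(j/p))$. So the motivic periods of $M$ lie in $\mathcal H_S$. They lie in $C_{k-1}$, since the unipotent radical acts trivially on the $k$ graded pieces of $M$. Apply Theorem A and the period map.

(2) Let $S$ be the set of all primes. Cyclotomic units have finite index in the units of a cyclotomic field [Wa, Theorem 8.3]. Also, each $1-\eta$ has a power that is a rational number times a unit. Hence, by the Kronecker–Weber theorem,

$$\Gamma_S\cap(F^\times\otimes\mathbb Q)=(\mathcal O_F^\times\,\mathbb Q^\times)\otimes\mathbb Q.$$

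The groupoid of level $N$ has Kummer classes in $\Gamma(N)\subset\Gamma_S$, so the condition is necessary.

Conversely, if the condition holds, Theorem A expresses a finite spanning set of the motivic periods of $M$ by $\mathbb L$ and integrals of a single level $N$. The kernel of the action of the motivic Galois group on that groupoid then fixes all matrix coefficients of $M$. So it acts trivially on $M$. ∎

## 3. Logarithmic forms

Let $V$ be a $\mathbb Q$-vector space of dimension $d\ge1$. In this section we fix a subspace $Z\subset V^*$ and call a linear form *regular* if it is not in $Z$.

For $\lambda\in V^*\setminus0$, put $[\lambda]=d\lambda/\lambda$. Let $A_Z^\bullet$ be the $\mathbb Q$-algebra of differential forms generated by the $[\lambda]$ with $\lambda$ regular. It is the filtered union of the Orlik–Solomon algebras of finite sets of regular forms [OT].

For a subspace $Y\subset V^*$ of dimension $m$, let $A_Z(Y)$ be the span of the products $[\lambda_1]\cdots[\lambda_m]$ over all bases of $Y$ consisting of regular forms. Brieskorn's decomposition [OT] reads

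$$A_Z^m=\bigoplus_{\dim Y=m}A_Z(Y).\tag{5}$$

Let $\partial$ be the graded derivation with $\partial[\lambda]=1$. If $Z\ne V^*$, the complex

$$0\to A_Z^d\xrightarrow{\partial}A_Z^{d-1}\to\cdots\to A_Z^0\to0\tag{6}$$

is exact, because multiplication by a regular $[\lambda]$ is a contracting homotopy.

For $0\le j\le d-1$ put

$$B_Z^j=\bigoplus_{V^*=Y_1\oplus\dots\oplus Y_{d-j}}A_Z(Y_1)\otimes\dots\otimes A_Z(Y_{d-j}),$$

the sum being over ordered decompositions into nonzero subspaces. The bar differential, a signed sum of products of adjacent factors, makes $B_Z^\bullet$ a complex. Let $H_Z$ be its kernel in degree zero. A tensor lies in $H_Z$ exactly when multiplying any two adjacent factors kills it.

For linearly independent $\lambda_1,\dots,\lambda_d$, put $\lambda_{d+1}=0$ and define recursively

$$s(\varnothing)=1,\qquad s(\lambda_1,\dots,\lambda_d)={\sum}'(j-i)\,[\lambda_i-\lambda_j]\otimes s(\lambda^{(i)}).\tag{7}$$

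The forms in each resulting word are a basis of the lattice $\bigoplus\mathbb Z\lambda_i$. Call a basis $\lambda$ of $V^*$ *admissible* if $\lambda_i-\lambda_j$ is regular for all $1\le i<j\le d+1$.

**Lemma 3.1.** *The complex $B_Z^\bullet$ is exact in positive degrees. The space $H_Z$ is spanned by the $s(\lambda)$ with $\lambda$ admissible.*

*Proof.* **A normalization.** Let $\Lambda$ be a finite set of pairwise nonproportional regular forms. For distinct $\lambda,\lambda'\in\Lambda$, the linear map

$$V\to V^*/Z,\qquad v\mapsto\lambda'(v)\lambda-\lambda(v)\lambda'$$

is nonzero. Choose $v$ outside the kernels of all these maps and of all $\lambda\in\Lambda$. Rescale so that $\lambda(v)=1$ for every $\lambda\in\Lambda$. Then all differences $\lambda-\lambda'$ are regular.

**Exactness.** We claim that $\Lambda$ is contained in a finite supersolvable arrangement of regular forms with the same span. This is clear in rank at most one. In general, the differences $\lambda-\lambda'$ span the subspace of codimension one cut out by $v$. By induction they lie in a supersolvable arrangement $\Lambda'$ of regular forms spanning that subspace. The plane spanned by any two elements of $\Lambda$ contains an element of $\Lambda'$. So $\Lambda'$ is a modular flat of corank one in $\Lambda\cup\Lambda'$, which proves the claim.

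The Orlik–Solomon algebra of a supersolvable arrangement is Koszul [SY]. So its reduced bar complex in internal degree $d$ has homology only in tensor length $d$. By passage to the filtered union, the same holds for $A_Z^\bullet$. By (5), this bar complex is graded by the subspace $Y_1+Y_2+\cdots$ of $V^*$. The summand indexed by $V^*$ is $B_Z^\bullet$.

**The tensors $s(\lambda)$ lie in $H_Z$.** By induction it suffices to multiply the first two factors. Group the terms according to the two indices deleted first. For nonadjacent indices, the two orders of deletion cancel.

For adjacent indices $b,c$ with outer neighbours $a,f$, write $[ij]=[\lambda_i-\lambda_j]$. The contribution is

$$([bc]-[ab])([cf]-[ac])+([cf]-[bc])([bf]-[ab]).$$

It equals

$$\bigl([bc][cf]+[cf][bf]+[bf][bc]\bigr)+\bigl([ab][ac]+[ac][bc]+[bc][ab]\bigr),$$

and both brackets vanish by the Arnold relation. If $b=1$, omit the terms containing $a$.

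**They span $H_Z$.** Let $\xi=\sum c_\lambda[\lambda_1]\otimes\dots\otimes[\lambda_d]\in H_Z$. Normalize the forms that occur, as above. Call a letter $[\mu]$ *horizontal* if $\mu(v)=0$ and *vertical* otherwise.

Each basis $(\lambda_d,\dots,\lambda_1)$ is admissible. Every word in $s(\lambda_d,\dots,\lambda_1)$ ends with a vertical letter, and its only purely vertical term is $[\lambda_1]\otimes\dots\otimes[\lambda_d]$. So every word occurring in

$$\xi'=\xi-\sum c_\lambda\,s(\lambda_d,\dots,\lambda_1)\in H_Z$$

contains a horizontal letter and ends with a vertical one.

Suppose $\xi'\ne0$. Among its words with the fewest horizontal letters, choose one for which the sum of their positions is largest. It contains a horizontal letter $h$ immediately followed by a vertical letter $y$.

Fix the letters in all other positions. For letters $\alpha,\beta$ in the plane of $h$ and $y$, let $c(\alpha,\beta)$ be the coefficient in $\xi'$ of the word with $\alpha,\beta$ in these two positions. By (5), $\sum c(\alpha,\beta)\,\alpha\beta=0$. Apply $\partial$ and take the coefficient of $y$:

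$$\sum_\alpha c(\alpha,y)=\sum_\beta c(y,\beta).$$

The only horizontal letter in the plane is $h$. By our choice of word, every term other than $c(h,y)$ vanishes. Hence $c(h,y)=0$, a contradiction. ∎

## 4. Reduction to a vanishing theorem

Let $\mathbb A$ be the ring of finite adeles of $\mathbb Q$, and put $V_{\mathbb A}=V\otimes\mathbb A$. For $x\in V_{\mathbb A}$, let $\operatorname{supp}x=\{p:x_p\ne0\}$. For a finite set $\Sigma$ of primes, define the open set

$$V_\Sigma=\{x\in V_{\mathbb A}:\Sigma\subset\operatorname{supp}x\}.$$

Apply §3 to the subspace

$$Z(x)=\{\lambda\in V^*:\lambda(x_p)=0\text{ for all }p\in S\},$$

and write $A_x$, $B_x$, $H_x$ for the resulting objects. Regularity of a given form is an open condition on $x$. So these objects are the stalks of subsheaves $A$, $B$, $H$ of constant sheaves on $V_{\mathbb A}$.

We write $C_c(X,\mathcal F)$ for compactly supported sections of a sheaf $\mathcal F$, and $C_c(X)$ for locally constant compactly supported $\mathbb Q$-valued functions. Our spaces are locally compact and totally disconnected. Hence $C_c$ is exact and commutes with colimits, and exactness can be checked on stalks. Put

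$$\mathcal N_\Sigma(V)=C_c(V_\Sigma,A^d),\qquad\mathcal N(V)=\mathcal N_\varnothing(V).$$

The discrete group $GL(V)$ acts on these spaces. Its action on functions is $(gf)(x)=f(g^{-1}x)$.

Call a representation of $GL(V)$ *dual-polynomial* if it is a direct sum of summands of tensor powers of $V^*$. An example is the ring $\mathbb Q[V]$ of polynomial functions on $V$.

**Theorem 4.1.** *Let $\Sigma$ be a finite set of primes that is either empty or meets $S$. For every dual-polynomial representation $E$,*

$$H_j\bigl(GL(V),\mathcal N_\Sigma(V)\otimes E\bigr)=0\qquad\text{for }j<d-1.$$

We will use two standard consequences of long exact sequences in group homology.

- **(R)** If $0\to X_0\to X_1\to\dots\to X_m\to0$ is exact and $H_{j+k-1}(G,X_k)=0$ for all $k\ge1$, then $H_j(G,X_0)=0$.
- **(L)** If $X$ has a left resolution by modules with no homology below degree $c$, then $X$ has no homology below degree $c$.

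*Proof of Proposition 2.2, assuming Theorem 4.1.* First consider dimension one, with coordinate $u$. The space $\mathcal N(\mathbb Q)$ consists of the functions supported where $u$ is regular. For $a\in\mathbb Q/\mathbb Z$, the form $u$ is regular on all of $a+\widehat{\mathbb Z}$ exactly when $e(a)$ is $S$-regular. For such $a$ and integers $m\ge1$, set

$$\rho\bigl(\mathbf 1_{m(a+\widehat{\mathbb Z})}\otimes u^l/l!\bigr)=m^l\langle a;l\rangle.$$

By (3), this defines a $\mathbb Q^\times$-invariant map $\rho:\mathcal N(\mathbb Q)\otimes\mathbb Q[u]\to\mathcal P$. It is surjective by Lemma 2.1. By invariance, $\rho$ is defined for any line, independently of a coordinate.

Now let $V=\mathbb Q^d$ and $G=GL(V)$. Put

$$\mathbf B^j=C_c(V_{\mathbb A},B^j)\otimes\mathbb Q[V],\qquad\mathbf H=C_c(V_{\mathbb A},H)\otimes\mathbb Q[V].$$

Decompositions of $V^*$ correspond to decompositions of $V$, and

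$$\mathbf B^j=\bigoplus_{V=V_1\oplus\dots\oplus V_{d-j}}\ \bigotimes_i\bigl(\mathcal N(V_i)\otimes\mathbb Q[V_i]\bigr).$$

Here $\sum_i(\dim V_i-1)=j$. So Shapiro's lemma, the Künneth formula and Theorem 4.1 give $H_n(G,\mathbf B^j)=0$ for $n<j$. By Lemma 3.1, the sequence

$$0\to\mathbf B^0/\mathbf H\to\mathbf B^1\to\dots\to\mathbf B^{d-1}\to0$$

is exact. By (R), we get $H_0(G,\mathbf B^0/\mathbf H)=0$.

Applying $\rho^{\otimes d}$ to each summand gives a $G$-invariant surjection $\rho_d:\mathbf B^0\to\mathcal P^{\otimes d}$. It follows that

$$\rho_d(\mathbf H)=\mathcal P^{\otimes d}.$$

By Lemma 3.1 and compactness, $\mathbf H$ is spanned by elements $\mathbf 1_X\otimes s(\lambda)\otimes\Phi$, where $X$ is compact open and $\lambda$ is admissible at every point of $X$. Acting by $G$, we may assume that $\lambda=(u_1,\dots,u_d)$. Acting by a scalar, which fixes $s(\lambda)$, we may also assume that $X$ is a union of cosets $a+\widehat{\mathbb Z}^d$. Admissibility on such a coset says that $e(a_i-a_j)$ is $S$-regular for all $i<j\le d+1$.

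Each word of $s(u)$ comes from a $\mathbb Z$-basis $\mu_1,\dots,\mu_d$ of $\bigoplus\mathbb Zu_i$. In these coordinates, $a+\widehat{\mathbb Z}^d$ is the product of the cosets $\mu_i(a)+\widehat{\mathbb Z}$. Comparing the recursions (4) and (7) therefore gives

$$\rho_d\bigl(\mathbf 1_{a+\widehat{\mathbb Z}^d}\otimes s(u)\otimes\Phi\bigr)=\text{the symbol of }I(a,\Phi).$$

Hence the symbols of $S$-regular integrals span $\mathcal P^{\otimes d}$. ∎

## 5. Proof of the vanishing theorem

An irreducible algebraic representation of $GL(V)$ has *degree* $e$ if each scalar $t$ acts by $t^e$. Irreducible dual-polynomial representations have degree at most zero.

For finite sets of primes $\Sigma$ and $T$, let $\mathbb A^T$ denote the finite adeles away from $T$, and put

$$J_\Sigma(V,T)=\Bigl(\prod_{p\in T}|\det|_p\Bigr)\otimes C_c\bigl(\{x\in V\otimes\mathbb A^T:x_p\ne0\text{ for }p\in\Sigma\setminus T\}\bigr).$$

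Normalize Haar measures using a lattice in $V$. For $T\subset T'$, integration over the components at the primes of $T'\setminus T$ gives a $GL(V)$-equivariant surjection $J_\Sigma(V,T)\to J_\Sigma(V,T')$.

The following proposition is proved in §6.

**Proposition 5.1.** *Let $\dim V=n\ge1$, and let $E$ be an irreducible algebraic representation of degree $e$.*

*(a) If $n\ge2$, $\Sigma\ne\varnothing$ and $E$ is dual-polynomial, then $H_j(GL(V),C_c(V_\Sigma)\otimes E)=0$ for $j<2n-2$.*

*(b) If $T\ne\varnothing$, then $H_j(GL(V),J_\Sigma(V,T)\otimes E)=0$ unless $e=n$ and $j\ge n-1$.*

*Proof of Theorem 4.1.* We use induction on $d$. For $d=1$ there is nothing to prove, so let $d\ge2$.

The stalks of $A^d$ vanish outside $\bigcup_{p\in S}V_{\{p\}}$. The Čech complex of this cover is a left resolution of $\mathcal N(V)$ by sums of modules $\mathcal N_\Sigma(V)$ with $\varnothing\ne\Sigma\subset S$. By (L), we may assume that $\Sigma$ meets $S$.

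Then $Z(x)\ne V^*$ for all $x\in V_\Sigma$. So (6) gives an exact sequence

$$0\to\mathcal N_\Sigma(V)\to X_1\to\dots\to X_d\to0,\qquad X_k=C_c(V_\Sigma,A^{d-k}).$$

By (R), it suffices to prove

$$H_j(GL(V),X_k\otimes E)=0\qquad\text{for }j<d+k-2.\tag{8}$$

For $k=d$ this is Proposition 5.1(a). Assume $1\le k<d$.

**Step 1: passage to a Levi subgroup.** Fix a subspace $K\subset V$ of dimension $k$. Put $W=V/K$ and $R=\operatorname{Hom}(W,K)$, and choose a splitting $V=K\oplus W$. By (5), $X_k$ is induced from the module

$$\mathcal M=C_c(V_\Sigma,A(K^\perp))$$

of the parabolic subgroup $(GL(K)\times GL(W))\ltimes R$. The stalk of $A(K^\perp)$ at $x$ is the space $A_y(W^*)$ attached to the image $y\in W_{\mathbb A}$ of $x$.

Each element of $\mathcal M$ is fixed by some lattice in $R$. So for any lattice $R_0\subset R$, the module $\mathcal M$ is a direct sum of irreducible representations of finite quotients of $R_0$. The nontrivial ones have no $R_0$-homology. Taking the union over $R_0$ gives

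$$H_i(R,\mathcal M)=\mathcal M_R\otimes\textstyle\bigwedge^i(K\otimes W^*).$$

Filter $E$ so that $R$ acts trivially on the graded pieces. By Shapiro's lemma and the Hochschild–Serre spectral sequence, (8) follows if

$$H_m\bigl(GL(K)\times GL(W),\ \mathcal M_R\otimes(E'\boxtimes E'')\bigr)=0\qquad\text{for }i+m<d+k-2,\tag{9}$$

for every irreducible constituent $E'\boxtimes E''$ of $\bigwedge^i(K\otimes W^*)\otimes E$. In any such constituent, $E''$ is dual-polynomial and $\deg E'\le i$.

**Step 2: a resolution of $\mathcal M_R$.** Write $J(T)=J_\Sigma(K,T)$. View $\mathcal M$ as the compactly supported sections of a sheaf on $W_{\mathbb A}$. Its stalk at $y$ is

$$A_y(W^*)\otimes C_c(K_{\Sigma\setminus\operatorname{supp}y}).$$

An element $r\in R$ acts on this stalk through translation by $r(y)$. Since $R$ is dense in $R\otimes\mathbb A$, these translations have the same closure in $K_{\mathbb A}$ as $\bigoplus_{p\in\operatorname{supp}y}K\otimes\mathbb Q_p$.

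The coinvariants of a smooth representation do not change when the acting subgroup is replaced by its closure. Also, the translation coinvariants of $C_c(K\otimes\mathbb Q_p)$ are given by integration. So the stalk of $\mathcal M_R$ at $y$ is

$$A_y(W^*)\otimes\varinjlim_{T\subset\operatorname{supp}y}J(T).\tag{10}$$

Given $h\in J(T)$ and $f\in\mathcal N_T(W)$, lift $h$ to $\tilde h\in J(\varnothing)=C_c(K_\Sigma)$. By (10), the class of $\tilde h\otimes f$ in $\mathcal M_R$ is independent of the lift. We obtain an equivariant complex

$$\cdots\to\bigoplus_{T_0\subsetneq T_1}J(T_0)\otimes\mathcal N_{T_1}(W)\to\bigoplus_{T_0}J(T_0)\otimes\mathcal N_{T_0}(W)\to\mathcal M_R\to0.\tag{11}$$

Its term in degree $r$ is the sum of $J(T_0)\otimes\mathcal N_{T_r}(W)$ over chains $T_0\subsetneq\dots\subsetneq T_r$ of finite sets meeting $S$. The differential is the alternating sum of deletions, using integration and extension by zero at the two ends.

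This complex is exact. If $\operatorname{supp}y$ misses $S$, all its stalks at $y$ vanish. Otherwise the finite subsets of $\operatorname{supp}y$ meeting $S$ form a directed set, cofinal in (10). The stalk of (11) is then $A_y(W^*)$ tensored with the augmented standard complex for the derived colimit of $J$ over this set. Directed colimits are exact.

**Step 3: counting degrees.** Tensor (11) with $E'\boxtimes E''$. Apply the Künneth formula, using Proposition 5.1(b) for $K$ and the induction hypothesis for $W$.

If $\deg E'\ne k$, the terms of the resolution have no homology at all. If $\deg E'=k$, they have no homology below degree

$$(k-1)+(d-k-1)=d-2,$$

and in this case $i\ge k$. By (L), this proves (9). ∎

## 6. The automorphic calculation

It remains to prove Proposition 5.1. We extend scalars to $\mathbb C$.

First take $n=1$ in (b), and choose $\ell\in T$. The element $\ell\in\mathbb Q^\times$ acts with finite orbits on $C_c(\mathbb A^T)$. So it acts semisimply on the coefficient module, with eigenvalues of absolute value $\ell^{e-1}$. A central element acts trivially on group homology. Hence the homology vanishes unless $e=1$.

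From now on $n\ge2$ and $G=GL_n$. Let $\Pi=\bigotimes'_p\Pi_p$ be $C_c(V_\Sigma)$ in case (a) and $J_\Sigma(V,T)$ in case (b). Write $\nu=|\det|$, both locally and globally. Each $\Pi_p$ is one of

$$C_c(\mathbb Q_p^n),\qquad C_c(\mathbb Q_p^n\setminus0),\qquad\nu,$$

and it is the first for almost all $p$. The dual of $H_j(G(\mathbb Q),\Pi\otimes E)$ is $\operatorname{Ext}^j_{G(\mathbb Q)}(\Pi,E^*)$. For $p$-adic and adelic groups, Ext is taken in the category of smooth representations.

### 6.1. Reduction to induced representations

Choose a resolution $Q_\bullet\to\Pi$ by direct sums of the projective modules $\mathbb C[G(\mathbb A)/U]$, with $U$ compact open. For a smooth $(\mathfrak{sl}_n,O(n))\times G(\mathbb A)$-module $\mathcal V$, put

$$h^b(\mathcal V)=H^b(\mathfrak{sl}_n,O(n);\mathcal V\otimes E^*).$$

Let $\mathbb H^*(\mathcal V)$ be the total cohomology of

$$\operatorname{Hom}_{G(\mathbb A)}\bigl(Q_\bullet,\ C^\bullet(\mathfrak{sl}_n,O(n);\mathcal V\otimes E^*)\bigr).$$

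The functor $\mathbb H^*$ takes short exact sequences to long exact sequences, and there is a spectral sequence

$$\operatorname{Ext}^a_{G(\mathbb A)}(\Pi,h^b(\mathcal V))\Rightarrow\mathbb H^{a+b}(\mathcal V).\tag{12}$$

Let $\mathcal C$ be the space of smooth $O(n)$-finite functions on $G(\mathbb Q)\backslash G(\mathbb R\times\mathbb A)$ that are fixed by some $U$, and on which positive real scalars $z$ act by $z^e$. Then

$$\mathbb H^*(\mathcal C)=\operatorname{Ext}^*_{G(\mathbb Q)}(\Pi,E^*).$$

Indeed, the double complex is $\operatorname{Hom}_{G(\mathbb Q)}(Q_\bullet,\Omega^\bullet\otimes E^*)$, where $\Omega^\bullet$ is the de Rham complex of the contractible space $G(\mathbb R)/\mathbb R_{>0}O(n)$. As a $G(\mathbb Q)$-module, each $Q_a$ is a sum of permutation modules with arithmetic stabilizers. These stabilizers act properly on that space, so each $\Omega^b\otimes E^*$ is acyclic for them.

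We use three results of Franke [Fr, Theorems 18 and 14, and §7.4]. See also [Gr], and [BW, III.3.3] for the third.

**(F1)** Let $\mathcal C_E\subset\mathcal C$ be the space of automorphic forms whose generalized infinitesimal character is that of $E$. This inclusion induces an isomorphism on $h^*$.

**(F2)** The module $\mathcal C_E$ has a finite filtration whose quotients are direct summands of direct sums of modules

$$\mathcal V_\tau=\operatorname{Ind}_P^G(\tau\otimes\mathcal S_P),\qquad\tau=\sigma_1\nu^{t_1}\boxtimes\dots\boxtimes\sigma_r\nu^{t_r}.$$

Here $P=LR$ is an upper block triangular parabolic, with Levi subgroup $L=\prod GL_{n_i}$ and unipotent radical $R$. The case $P=G$ is allowed. Each $\sigma_i$ is an irreducible unitary representation in the discrete automorphic spectrum. The space $\mathcal S_P$ consists of the polynomials on the Lie algebra of the centre of $L$ modulo scalars. Induction is **unnormalized**, and the real numbers $t_i$ satisfy

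$$t_i-t_{i+1}\ge\frac{n_i+n_{i+1}}2>0,\qquad\sum_in_it_i=e.\tag{13}$$

The inequalities say that the parameter for normalized induction lies in the closed positive chamber.

**(F3)** One has $h^b(\mathcal V_\tau)=\operatorname{Ind}_{P(\mathbb A)}^{G(\mathbb A)}(\tau_f)\otimes D^b_\tau$, where

$$D_\tau^b=\bigoplus_iH^{b-i}\Bigl(\bigoplus_j\mathfrak{sl}_{n_j},\prod_jO(n_j);\ \bigl(\tau_\infty\otimes H^i(\mathfrak r,E^*)\bigr)^{\mathfrak z}\Bigr).\tag{14}$$

Here $\mathfrak r=\operatorname{Lie}R$, and $\mathfrak z$ is the centre of $\operatorname{Lie}L$.

By Harish-Chandra's finiteness theorem, for each $U$ only finitely many summands in (F2) have $h^*(\mathcal V_\tau)^U\ne0$. So the direct sum of their cohomologies is also their product in the smooth category, and Ext can be computed summand by summand. By (12), Proposition 5.1 is reduced to the following claim.

**Claim 6.1.** *Suppose $\operatorname{Ext}^*_{G(\mathbb A)}(\Pi,\operatorname{Ind}\tau_f)\ne0$. In case (a), $D^b_\tau=0$ for $b<2n-2$. In case (b), $e=n$ and $D^b_\tau=0$ for $b<n$.*

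### 6.2. Four lemmas

**Lemma 6.2.** *If $\operatorname{Ext}^*_{G_1}(X_1,\pi_1)=0$ and $\pi_2$ is admissible, then $\operatorname{Ext}^*_{G_1\times G_2}(X_1\boxtimes X_2,\pi_1\boxtimes\pi_2)=0$.*

*Proof.* Resolve $X_2$ by sums of modules $\mathbb C[G_2/U]$. For one such module, the Ext group is $\operatorname{Ext}^*_{G_1}(X_1,\pi_1)\otimes\pi_2^U=0$. ∎

The next lemma uses two results of Bernstein [Re]. One is the second adjointness theorem. The other is that irreducible representations with different cuspidal supports have no Ext in any degree.

**Lemma 6.3.** *Let $m\ge2$, and let $\pi$ be an irreducible smooth representation of $GL_m(\mathbb Q_p)$. Let $X$ be $C_c(\mathbb Q_p^m)$ or $C_c(\mathbb Q_p^m\setminus0)$. If $\operatorname{Ext}^*(X,\pi)\ne0$, then the cuspidal support of $\pi$ contains $|\cdot|^{(m-1)/2}$ and contains $|\cdot|^{(3-m)/2}$. Moreover,*

$$\operatorname{Ext}^*(C_c(\mathbb Q_p^m\setminus0),\mathbf 1)=0.$$

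*Proof.* The module $C_c(\mathbb Q_p^m\setminus0)$ is the unnormalized induction of $C_c(\mathbb Q_p^\times)\boxtimes\mathbf 1$ from the stabilizer of a line. The modulus character of this parabolic is $\delta(a,g)=|a|^{m-1}|\det g|^{-1}$. So in normalized induction the $GL_{m-1}$-factor is $\nu^{1/2}$, whose cuspidal support is

$$|\cdot|^{(m-1)/2},\ |\cdot|^{(m-3)/2},\ \dots,\ |\cdot|^{(3-m)/2}.$$

By second adjointness, a nonzero Ext forces some constituent of the normalized opposite Jacquet module of $\pi$ to have this cuspidal support on $GL_{m-1}$. This proves the first assertion for $C_c(\mathbb Q_p^m\setminus0)$.

The module $C_c(\mathbb Q_p^m)$ is an extension of $\mathbf 1$ by $C_c(\mathbb Q_p^m\setminus0)$. The cuspidal support of $\mathbf 1$ also contains both characters, so the first assertion holds for it too.

Finally, the normalized opposite Jacquet module of $\mathbf 1$ is $\delta^{1/2}$. On $GL_{m-1}$ this is $\nu^{-1/2}\ne\nu^{1/2}$, which gives the last assertion. ∎

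**Lemma 6.4.** *Let $\sigma$ be an irreducible unitary discrete automorphic representation of $GL_m$, with $m\ge1$. Let $t$ be real.*

1. *Suppose $t\le0$ and the cuspidal support of $\sigma_p\nu^t$ contains $|\cdot|^{(m-1)/2}$ for almost all $p$. Then $t=0$ and $\sigma=\mathbf 1$.*
2. *Suppose $t=1$ and it contains $|\cdot|^{(3-m)/2}$ for almost all $p$. Then $\sigma=\mathbf 1$.*

*Proof.* By Mœglin–Waldspurger [MW], there are a factorization $m=ab$ and a unitary cuspidal representation $\kappa$ of $GL_a$ such that $\sigma$ is the Langlands quotient of

$$\kappa\nu^{(b-1)/2}\times\dots\times\kappa\nu^{(1-b)/2}.$$

At unramified primes, the real exponents of $\kappa_p$ lie in $(-\frac12,\frac12)$, by Jacquet–Shalika [JS, Corollary 2.5]. So those of $\sigma_p\nu^t$ lie in $(t-\frac b2,t+\frac b2)$.

Either hypothesis now gives $b>m-1$. Hence $\sigma=\kappa\circ\det$ for a unitary Hecke character $\kappa$. The cuspidal support consists of the characters $\kappa_p|\cdot|^{t+(m+1)/2-j}$ for $1\le j\le m$. In case 1 we must have $j=1$ and $t=0$. In case 2 we must have $j=m$. In both cases $\kappa_p=1$ for almost all $p$, so $\kappa=1$. ∎

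**Lemma 6.5.** *Let $E_0$ be an irreducible algebraic representation of $GL_m$ of degree $-m$. Then $H^j(\mathfrak{sl}_m,O(m);\nu\otimes E_0)=0$ for $j<m$.*

*Proof.* By Wigner's lemma [BW, I.4], the cohomology vanishes unless $E_0$ is trivial on $SL_m$. In that case $E_0=\det^{-1}$, and the cochains are

$$\operatorname{Hom}_{O(m)}\bigl(\textstyle\bigwedge^j\mathfrak p,\ \operatorname{sgn}\det\bigr),$$

where $\mathfrak p$ is the space of traceless symmetric matrices.

By the first fundamental theorem for the orthogonal group, such a form is a sum of complete contractions involving exactly one determinant tensor. The $m$ slots of that tensor are joined in pairs by products of the given matrices. A product of at most one matrix is symmetric and contributes zero. So each pair of slots uses at least two matrices, and $j\ge m$. ∎

### 6.3. Proof of Claim 6.1

By Lemma 6.2 and Frobenius reciprocity, the hypothesis implies

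$$\operatorname{Ext}^*_{L(\mathbb Q_p)}\bigl((\Pi_p)_{R(\mathbb Q_p)},\tau_p\bigr)\ne0\qquad\text{for every }p.\tag{15}$$

We will use that Ext vanishes when a central element acts on its two arguments by different scalars.

**Case (b).** For $p\in T$ we have $\Pi_p=\nu$. Comparing central characters in (15) gives $t_i=1$ for all $i$. By (13), $r=1$ and $e=n$. Lemmas 6.3 and 6.4(2) then give $\tau=\nu$. Lemma 6.5 shows that $D_\tau^b=0$ for $b<n$.

**Case (a).** Here $e\le0$. Suppose first that $r=1$. Then $t_1\le0$, and Lemmas 6.3 and 6.4(1) give $\tau=\mathbf 1$. At a prime $p\in\Sigma$, this contradicts (15) and the last assertion of Lemma 6.3. Hence $r\ge2$.

Let $0=F_0\subset F_1\subset\dots\subset F_r=\mathbb Q_p^n$ be the flag stabilized by $P$. The $R(\mathbb Q_p)$-orbits in $F_i\setminus F_{i-1}$ are the cosets of $F_{i-1}$. Integrating along them shows that $(\Pi_p)_{R(\mathbb Q_p)}$ has a filtration with quotients

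$$Y_i=\underbrace{\nu\boxtimes\dots\boxtimes\nu}_{i-1}\boxtimes\,C_c(\mathbb Q_p^{n_i}\setminus0)\boxtimes\underbrace{\mathbf 1\boxtimes\dots\boxtimes\mathbf 1}_{r-i},\qquad1\le i\le r,$$

together with the trivial representation if $p\notin\Sigma$.

The trivial representation cannot contribute to (15), since the $t_j$ are distinct. If $Y_i$ contributes, central characters give $t_j=1$ for $j<i$ and $t_j=0$ for $j>i$. If $i<r$, then $t_r=0$ and all other $t_j$ are positive, which contradicts $\sum n_jt_j=e\le0$. So $i=r$, and (13) gives

$$r=2,\qquad t_1=1,\qquad t_2<0.$$

Thus $Y_2$ contributes at every prime $p$. By Lemma 6.2,

$$\operatorname{Ext}^*(\mathbf 1,\sigma_{1,p})\ne0\qquad\text{and}\qquad\operatorname{Ext}^*\bigl(C_c(\mathbb Q_p^{n_2}\setminus0),\sigma_{2,p}\nu^{t_2}\bigr)\ne0.$$

The first condition says that $\sigma_{1,p}$ has the cuspidal support of $\mathbf 1$. So $\sigma_1=\mathbf 1$, by Lemma 6.4(1). If $n_2\ge2$, the second condition and Lemmas 6.3 and 6.4(1) would give $t_2=0$. Therefore $n_2=1$, and

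$$L=GL_{n-1}\times GL_1,\qquad\tau=\nu\boxtimes\chi$$

for a Hecke character $\chi$.

Consider an irreducible constituent of $H^i(\mathfrak r,E^*)$ that contributes to (14). Invariance under $\mathfrak z$ forces it to have degree $-(n-1)$ for $GL_{n-1}$. It is a constituent of $\bigwedge^i\mathfrak r^*\otimes E^*$. For $GL_{n-1}$, the representation $\mathfrak r^*$ has degree $-1$. All constituents of $E^*$ have nonnegative degree, because $E$ is dual-polynomial. Hence $i\ge n-1$.

Lemma 6.5, applied to $GL_{n-1}$, gives $b-i\ge n-1$. Therefore $b\ge2n-2$. ∎

This proves Proposition 5.1, and with it Theorem 4.1, Proposition 2.2, Theorem A and Corollaries B and C.

## References

[BFG] D. Blasius, J. Franke, F. Grunewald, *Cohomology of S-arithmetic subgroups in the number field case*, Invent. Math. 116 (1994).

[Br] F. Brown, *Mixed Tate motives over $\mathbb Z$*, Ann. of Math. 175 (2012).

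[BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.

[BY] A. Borel, J. Yang, *The rank conjecture for number fields*, Math. Res. Lett. 1 (1994).

[CRR] S. Charlton, D. Radchenko, D. Rudenko, *Multiple polylogarithms and the Steinberg module*, arXiv:2505.02202.

[De] P. Deligne, *Le groupe fondamental unipotent motivique de $\mathbb G_m-\mu_N$, pour $N=2,3,4,6$ ou $8$*, Publ. Math. IHÉS 112 (2010).

[DG] P. Deligne, A. Goncharov, *Groupes fondamentaux motiviques de Tate mixte*, Ann. Sci. ENS 38 (2005).

[Es] P. Eskandari, *On blended extensions in filtered abelian categories and motives with maximal unipotent radicals*, arXiv, July 2023.

[Fr] J. Franke, *Harmonic analysis in weighted $L_2$-spaces*, Ann. Sci. ENS 31 (1998).

[Go1] A. Goncharov, *The dihedral Lie algebras and Galois symmetries of $\pi_1^{(l)}(\mathbb P^1-(\{0,\infty\}\cup\mu_N))$*, Duke Math. J. 110 (2001).

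[Go2] A. Goncharov, *Galois symmetries of fundamental groupoids and noncommutative geometry*, Duke Math. J. 128 (2005).

[Gr] H. Grobner, *Residues of Eisenstein series and the automorphic cohomology of reductive groups*, Compositio Math. 149 (2013).

[Hi] M. Hirose, *Mixed Tate motives and cyclotomic multiple zeta values of level $2^n$ or $3^n$*, arXiv:2408.15975.

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations I*, Amer. J. Math. 103 (1981).

[KRS] A. Kupers, D. Rudenko, I. Sierra, *Mixed Tate motives over number fields*, arXiv:2608.26392.

[MW] C. Mœglin, J.-L. Waldspurger, *Le spectre résiduel de $GL(n)$*, Ann. Sci. ENS 22 (1989).

[OT] P. Orlik, H. Terao, *Arrangements of hyperplanes*, Springer, 1992.

[Re] D. Renard, *Représentations des groupes réductifs $p$-adiques*, SMF, 2010.

[SV] R. Sharifi, A. Venkatesh, *Eisenstein cocycles in motivic cohomology*, Compositio Math. 160 (2024).

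[SY] B. Shelton, S. Yuzvinsky, *Koszul algebras from graphs and hyperplane arrangements*, J. London Math. Soc. 56 (1997).

[Wa] L. Washington, *Introduction to cyclotomic fields*, 2nd ed., Springer, 1997.
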